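\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\EE}{\mathbb E}

\begin{document}

\title{Stable convergence to equilibrium and linear response near toral extensions and Anosov flows in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a criterion for a partially hyperbolic diffeomorphism with isometric center to have stable statistics. This means that every nearby diffeomorphism has a unique physical measure, that this measure is reached at a uniform exponential speed, and that it depends on the map in a $C^k$ way, with derivative given by Ruelle's formula. The perturbations need not preserve a volume or a fibration. We apply the criterion to an open and dense set of time-one maps of transitive Anosov flows, and of circle extensions of any transitive Anosov diffeomorphism, in every dimension and with no bunching assumption. We also apply it to generic toral extensions of any rank over volume preserving Anosov maps with one dimensional unstable bundle. Stable exponential convergence was known near generic volume preserving Anosov flows in dimension three.
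\end{abstract}

\section{Introduction}

Two basic questions about a physical measure are how fast it attracts smooth initial distributions and how it moves when the dynamics is changed. Galatolo \cite{G} showed that an answer to the first question for one map gives a modulus of continuity in the second. He deduced H\"older stability for slowly mixing toral extensions of expanding maps, and gave examples where the dependence is not differentiable. For mixing hyperbolic attractors much more is true: convergence is exponential for all nearby maps, and the physical measure is a smooth function of the map \cite{Ru,GL}. We ask whether this stronger picture is typical for the simplest nonhyperbolic systems, toral extensions and time-one maps of Anosov flows, when arbitrary smooth perturbations are allowed. Such perturbations destroy the isometry of the central direction, and their central Lyapunov exponents may have either sign or vanish.

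For rapidly mixing systems of this kind, Dolgopyat \cite{D2} proved differentiability of the $u$-Gibbs states at the unperturbed map. Zhang \cite{Z} obtained smooth dependence on a whole neighborhood for circle extensions of linear expanding circle maps (see also \cite{CL}). These maps have no stable direction. For diffeomorphisms the low regularity of the strong foliations is a serious obstacle. It was recently overcome by Tsujii and Zhang \cite{TZ2}, whose theorem is the closest to ours: every map near the time-one map of a generic volume preserving Anosov flow \emph{in dimension three} converges exponentially to a unique physical measure. Their proof uses one dimensional stable and unstable leaves. Even for unperturbed systems the dimension has been a barrier. Exponential mixing is known for contact flows \cite{L}, under smoothness assumptions on the strong foliations \cite{D1,BW}, and in dimension three \cite{T,TZ1}, while for generic flows in any dimension superpolynomial mixing is proved in \cite{FMT}. For circle extensions of Anosov surface maps see \cite{N,Le}.

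We remove the restrictions on dimension and volume, and we prove smooth dependence of the physical measure. The property we establish is the following. Recall that a $u$-Gibbs state is an invariant probability measure with absolutely continuous conditional measures on strong unstable leaves.

\begin{definition}
A partially hyperbolic $C^\infty$ diffeomorphism $F_0$ has \emph{stable statistics} if there are a neighborhood $\cU$ of $F_0$ in $\mathrm{Diff}^\infty(M)$ and constants $C,\sigma>0$ with these properties.
\begin{description}
\item[S1] Each $F\in\cU$ has a unique $u$-Gibbs state $\mu_F$. Its basin has full volume, and both for $\nu=\vol$ and for $\nu=\mu_F$,
\[
\Big|\int\varphi\circ F^n\,\psi\,d\nu-\int\varphi\,d\mu_F\int\psi\,d\nu\Big|\le Ce^{-\sigma n}\|\varphi\|_{C^1}\|\psi\|_{C^1}.
\]
\item[S2] For each $k\ge1$ there is a neighborhood $\cU_k\subset\cU$ of $F_0$ such that, for every smooth family $F_t\in\cU_k$ and every $\varphi\in C^{k+1}$, the function $t\mapsto\int\varphi\,d\mu_{F_t}$ is $C^k$. With $X_t=(\partial_tF_t)\circ F_t^{-1}$,
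\begin{equation}\label{ruelle}
\frac d{dt}\int\varphi\,d\mu_{F_t}=\sum_{n\ge0}\int D(\varphi\circ F_t^n)\,X_t\,d\mu_{F_t},
\end{equation}
and the series converges exponentially.
\end{description}
\end{definition}

\noindent\textbf{Main results.} The argument has four parts.
\begin{description}
\item[a)] Uniform exponential convergence near a map with isometric center implies S1 and S2 (Section \ref{s2}).
\item[b)] A regularization inequality holds when $E^s\oplus E^u$ is rough along unstable leaves (Sections \ref{s3} and \ref{s4}).
\item[c)] This gives a general criterion for stable statistics (Section \ref{s5}).
\item[d)] The criterion holds densely for toral extensions and Anosov flows (Section \ref{s6}).
\end{description}

For a one dimensional center the criterion reads as follows. Theorem \ref{general} is the version for centers of any dimension.

\begin{theorem}\label{thA}
Let $F_0$ be a $C^\infty$ partially hyperbolic diffeomorphism with one dimensional isometric center, all of whose unstable leaves are dense. Suppose that, for some $r_0$, every $C^{r_0}$ vector field along an open piece of unstable leaf which takes values in $E^s\oplus E^u$ takes values in $E^u$. Then $F_0$ has stable statistics.
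\end{theorem}

Our main application is the following.

\begin{theorem}\label{thB}
In each of the following families, on a closed connected manifold of any dimension, the maps with stable statistics contain a $C^\infty$ open and dense set.
\begin{enumerate}
\item Time-one maps of transitive $C^\infty$ Anosov flows.
\item Circle extensions $F_0(x,y)=(f(x),y+\tau(x))$ of a given transitive $C^\infty$ Anosov diffeomorphism $f$ of $M_0$, with $\tau\in C^\infty(M_0,\mathbb T)$.
\item Toral extensions of the same form, with $\tau\in C^\infty(M_0,\mathbb T^d)$ and $d$ arbitrary, when $f$ preserves a smooth volume and has one dimensional unstable bundle.
\end{enumerate}
\end{theorem}

In (1) and (2) nothing is assumed about Lyapunov exponents, bunching or invariant volumes. Item (3) includes all area preserving Anosov maps of $\mathbb T^2$ as bases. If $F_0$ preserves a smooth volume, the nearby maps are also topologically mixing (Remark \ref{supp}). Our criterion does not cover geodesic flows themselves, for which $E^s\oplus E^u$ is smooth. For centers of dimension $d\ge2$ we need a pinching assumption.

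The work is in b). Suppose that the iterates of an unstable disk keep a large component at a high central frequency. A martingale argument then shows that many orbits see almost no cancellation at almost all times. We prove that such orbits have arbitrarily small entropy, which is a contradiction. The entropy bound has to survive the lack of conformality on unstable leaves, and this is done in Lemmas \ref{jump} and \ref{regular}.

Several ideas come from earlier work. Cancellation between nearby branches is Dolgopyat's mechanism \cite{D1}; see \cite{DJ} for a related induction on scales. Roughness of $E^s\oplus E^u$ as a source of non-integrability comes from the templates of \cite{T,TZ1,EPZ}. The counting is in the spirit of the Erd\H os--Kahane argument \cite{PSS}, and Khalil \cite{K} used a related flattening principle to prove mixing. High smoothness is used as in Yomdin's theory \cite{Y}. The regularization inequality is an analogue of the asymptotic strong Feller property of \cite{HM}.

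\section{Smooth stability and convergence to equilibrium}\label{s2}

\subsection{Setting}

Let $F_0$ be a $C^\infty$ diffeomorphism of a closed connected manifold $M$, with a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into nontrivial bundles. The bundle $E^s$ is uniformly contracted and $E^u$ is uniformly expanded. We assume that the center is \emph{isometric}: $DF_0$ preserves a continuous Euclidean norm on $E^c$. Put $d=\dim E^c$.

The map $F$ varies in a neighborhood $\cU$ of $F_0$, which we shrink as needed. Constants are uniform in $F$. We fix an adapted metric and numbers $\theta<1<\Theta$ such that $\sup\|DF|E^s\|$ and $\sup\|DF^{-1}|E^u\|$ are less than $\theta$, and $\sup\|DF^{\pm1}\|<\Theta$. Put $\chi=-\log\theta$. Given $\varepsilon>0$, if $\cU$ is small then
\[
\|DF^{\pm n}|E^c\|\le Ce^{\varepsilon n}\qquad(n\ge0),
\]
with $C$ independent of $\varepsilon$.

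Let $W(z,t)$ be the ball of radius $t$ in the unstable leaf of $z$, and let $du$ be the leaf volume. We call $W(z)=W(z,1)$ a \emph{plaque}. The metric is scaled so that plaques are almost flat disks. Let $N=(E^u)^\perp\simeq TM/E^u$, and let $B$ be the action of $DF$ on $N$. There is an invariant splitting $N=N^s\oplus N^c$, given by the images of $E^s$ and $E^c$. We denote by $\alpha:N\to N^c$ the projection along $N^s$.

A \emph{frame} at $z$ is an isomorphism $w:\mathbb R^d\to N^c_z$. The \emph{relative distance} of frames at nearby points is $\|w^{-1}\|\,\|w-w'\|$, computed using Riemannian parallel transport. A field of frames along an unstable leaf is \emph{parallel} if the relative distance of $B^{-n}w(u)$ and $B^{-n}w(u')$ tends to $0$ for all $u,u'$. Covector fields $\xi=\omega\circ w^{-1}$, with $w$ parallel and $\omega\in(\mathbb R^d)^*$ constant, are also called parallel.

We use the following standard facts \cite{HPS,BP,PS}. In them $a\in(0,1)$ is a fixed small exponent.

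\begin{description}
\item[F1] Every frame extends to a unique parallel field, which we denote by the same letter. Stable and unstable plaques are uniformly smooth. So are $N^c$ and the parallel fields along unstable plaques, by the $C^r$ section theorem, since $F^{-1}$ contracts the plaques. These objects vary continuously with $(F,z)$ in every $C^r$ topology. The invariant bundles, the plaques (in the $C^1$ topology), the parallel fields and the conditional densities of $u$-Gibbs states are $a$-H\"older in the point.
\item[F2] A \emph{test density} is an $a$-H\"older function $\rho$ with compact support in a plaque. Its H\"older norm is $\|\rho\|_a$. The measure $F^n_*(\rho\,du)$ is a sum of test densities of total norm at most $C\|\rho\|_a$. There are $u$-Gibbs states. They, and the volume, are averages of test densities with bounded total norm. For $u$-Gibbs states the densities can be taken uniformly smooth.
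\item[F3] Stable holonomy between smooth transversals which are uniformly transverse to $E^s$ is absolutely continuous. If two corresponding points are at distance at most $\delta$ and their tangent planes are $O(\delta^a)$-close, the Jacobian there is $1+O(\delta^a)$.
\end{description}

For a section $v$ of $N$ over $W(z)$, let $\|v\|_r$ be its $C^r$ norm and $|v|_k$ the norm of its $k$-jet at $z$. The linearized graph transform is $(Av)(Fu)=Bv(u)$. We regard $A^\ell v$ as a section over $W(F^\ell z)$.

\begin{lemma}\label{graph}
For $k<r$ and $\ell\ge0$,
\begin{align}
\|A^\ell v\|_r&\le C_re^{\varepsilon\ell}\big(|v|_k+\theta^{k\ell}\|v\|_r\big),\label{A1}\\
|v|_k&\le C_r\Theta^{(k+1)\ell}|A^\ell v|_k.\label{A2}
\end{align}
The same holds for sections of $N/\ker\xi$, where $\xi\ne0$ is parallel and $\ker\xi\subset N^c$.
\end{lemma}

\begin{proof}
We have $A^\ell v=(B^\ell v)\circ F^{-\ell}$. On $W(F^\ell z)$ the derivatives of $F^{-\ell}$ of orders $1,\dots,r$ are $O(\theta^\ell)$. The cocycle $B^\ell$ is conjugate to $DF^\ell|E^s\oplus E^c$, so it is $O(e^{\varepsilon\ell})$. Differentiating the product $B^\ell\circ F^{-\ell}$ changes at most $r$ of its factors, and a factor changed $i$ steps before the end is $O(\theta^i)$. Hence its $C^r$ norm is $O(e^{\varepsilon\ell})$. Splitting $v$ into its Taylor polynomial of degree $k$ and a remainder gives \eqref{A1}. For \eqref{A2} write $v=B^{-\ell}(A^\ell v)\circ F^\ell$. The derivatives of order $p$ of $F^\ell$ and of $B^{-\ell}$ are $O(\Theta^{p\ell})$ and $O(\Theta^{(p+1)\ell})$.
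\end{proof}

\subsection{From convergence to response}

\begin{theorem}\label{response}
Suppose that there are $C,\sigma>0$ and probability measures $\mu_F$, $F\in\cU$, such that for all test densities
\begin{equation}\label{E}
\Big|\int\rho\,\varphi\circ F^n\,du-\int\varphi\,d\mu_F\int\rho\,du\Big|\le Ce^{-\sigma n}\|\rho\|_a\|\varphi\|_{C^1}.
\end{equation}
Then $F_0$ has stable statistics.
\end{theorem}

\begin{proof}
By F2 and \eqref{E}, every $u$-Gibbs state equals $\mu_F$, and the estimates in S1 hold. If $\int\varphi\,d\mu_F=0$, the same facts give $\int\varphi\circ F^i\,\varphi\circ F^{i+\ell}d\vol=O(e^{-\sigma\ell})$ uniformly in $i$. The strong law of large numbers follows, so the basin has full volume.

Call a disk \emph{admissible} if it is tangent to a fixed thin cone around the unstable bundle of $F_0$ and has uniformly bounded derivatives. Let $\rho$ be smooth with compact support in a disk $W$. Let $F_t\in\cU$ be a smooth family, and let $H_t$ be a smooth family of diffeomorphisms with $H_t(W)$ admissible. We claim that
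\begin{equation}\label{der}
\Big|\partial_t^p\int_W\rho\,\varphi\circ F_t^n\circ H_t\,du\Big|\le Ce^{c_p\varepsilon n}\|\varphi\|_{C^p},
\end{equation}
where $c_p$ depends only on $p$.

Fix a parameter $t_0$. Write $F=F_{t_0}$, and assume that $H_{t_0}$ is the identity. The submanifolds $F^iW$ have uniformly bounded geometry and are uniformly transverse to $E^s\oplus E^c$. So the proof of \eqref{A1} applies to their normal bundles. For $t$ very close to $t_0$, the image $F_t^iH_tW$ is the graph of a normal section $v_i(\cdot,t)$ over $F^iW$, with $v_i(\cdot,t_0)=0$. The image of $\rho\,du$ projects to a measure $g_i(\cdot,t)F^i_*(du)$. Differentiating $p$ times at $t_0$ the equations which give step $i+1$ from step $i$, we get
\[
\partial_t^pv_{i+1}=A\,\partial_t^pv_i+R_{i,p},\qquad
\partial_t^pg_{i+1}=(\partial_t^pg_i)\circ F^{-1}+R'_{i,p}.
\]
Here $R_{i,p}$ is a polynomial in the leaf derivatives of $\partial_t^qv_i$ and $\partial_t^qv_{i+1}$ with $q<p$. The term $R'_{i,p}$ is a polynomial in the leaf derivatives of $\partial_t^qv_i$ with $q\le p$, and of $\partial_t^qg_i,\partial_t^qg_{i+1}$ with $q<p$. The degrees depend only on $p$, and the coefficients are uniformly smooth, by bounded distortion. By \eqref{A1} and induction on $p$, every leaf derivative of $\partial_t^pv_n$ and $\partial_t^pg_n$ is $O(e^{c_p\varepsilon n})$. The integral in \eqref{der} equals $\int\varphi(\exp_uv_n)\,g_n\,dF^n_*(du)$, so the claim follows.

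Next we extend the convergence to admissible disks. Average $\rho\,du$ over transverse translations of size at most $\delta$ in a chart. This gives a density on $M$ with $C^1$ norm $O(\delta^{-\dim M})$, to which S1 applies. By \eqref{der}, the averaging changes the integral of $\varphi\circ F^n$ by $O(\delta e^{c_1\varepsilon n})$. Take $\delta=e^{-\sigma n/(2\dim M)}$. For small $\varepsilon$ we obtain convergence on admissible disks at the rate $\sigma'=\sigma/(4\dim M)$.

Finally put $b_n(t)=\int\varphi\circ F_t^n\,d\mu_{F_{t_0}}$. The plaques of $F_{t_0}$ are admissible, so $b_n(t)=\int\varphi\,d\mu_{F_t}+O(e^{-\sigma'n})$. By \eqref{der}, $\|b_n\|_{C^{k+1}}=O(e^{c_{k+1}\varepsilon n})$ locally in $t$. Shrink $\cU$ until $\varepsilon$ is small compared with $\sigma'/(kc_{k+1})$; this does not change $\sigma'$. By interpolation, $b_n$ converges exponentially in $C^k$. By invariance of $\mu_{F_{t_0}}$, the derivative $b_n'(t_0)$ is the sum of the first $n$ terms of \eqref{ruelle}.
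\end{proof}

\section{The systems and the averages we consider}\label{s3}

Our assumptions on $F_0$ are the following.
\begin{description}
\item[H1] Every unstable leaf is dense.
\item[H2] There is $r_0$ with this property. Let $\xi\neq0$ be parallel and let $v$ be a $C^{r_0}$ section of $N$, both over an open subset of an unstable leaf. If $\xi(\alpha v)\equiv0$, then $v$ takes values in $N^c$.
\item[H3] Either $d=1$, or $\sup_{z,\,n\ge0}\|DF_0^{-n}|E^u_z\|\,\|DF_0^{-n}|E^s_z\|<\infty$.
\end{description}
For $d=1$ these are the assumptions of Theorem \ref{thA}.

We will measure the oscillation of a function in the central direction at a large frequency $\lambda$. Put
\[
\Lambda=\lambda^\eta,\qquad\delta=\lambda^{-1+a/10}.
\]
The exponent $\eta>0$ is chosen after all the other exponents, and $\cU$ is chosen after $\eta$. Statements involving $\lambda$ are meant for $\lambda$ large. We only iterate for times $n\le2C_1\log\lambda$, where $C_1$ is fixed in Section \ref{count}, and we take $\varepsilon$ so small that $e^{\varepsilon n}\le\Lambda^{1/100}$. A \emph{$\lambda$-frame} is a frame with $\|w\|\le\Lambda^{1/10}/\lambda$ and $\|w^{-1}\|\le\Lambda^{1/10}\lambda$. If $\lambda w$ is an isometry at one point of a plaque, then during these times all iterates of $w$ on the plaque are $\lambda$-frames.

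Let $\zeta$ be a Schwartz function on $\mathbb R^d$ with $\zeta(0)=1$, whose Fourier transform is supported in the unit ball. Fix $\omega\in\mathbb R^d$ with $\frac12\le|\omega|\le2$, and define
\[
\Psi(s)=\Lambda^{-d}e^{i\omega\cdot s}\big(2^{-|p|}(\partial^p\zeta)(s/\Lambda)\big)_{p\in\mathbb N^d}\ \in\ \cH:=\ell^2(\mathbb N^d).
\]
For every $q$ we have $|\Psi(s)|+|\nabla\Psi(s)|\le C_q\Lambda^{-d}(1+|s|/\Lambda)^{-q}$. The reason for using a vector valued kernel is that translations act on it exactly. If $S=(S_1,\dots,S_d)$ are the backward shifts of $\cH$, then
\begin{equation}\label{U}
\Psi(s+y)=U(y)\Psi(s),\qquad U(y)=e^{i\omega\cdot y}\exp(2\Lambda^{-1}y\cdot S).
\end{equation}

For a continuous function $h$ put
\[
\cR h(z,w)=\int\Psi(s)\,h(\exp_zws)\,ds\ \in\cH .
\]
Let $\|h\|_*$ be the sum of $\|h\|_\infty$ and the Lipschitz constant of $h$ along stable leaves. From now on test densities may take values in the bounded operators of $\cH$.

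We say that $(z',w')$ is \emph{close} to $(z,w)$ if three conditions hold. First, $\dist(z,z')\le\delta$. Second, the unstable leaf of $z'$ is, near $z'$, the graph $\{\exp_uv(u)\}$ of a section $v$ of $N$ over $W(z)$, with $\|v\|_1\le\delta$. Third, the parallel fields $w,w'$ are at relative distance at most $\lambda^{-a/2}$ at corresponding points. We call $v$ the \emph{displacement}, and we write $\pi$ for the projection of its graph to $W(z)$.

\begin{lemma}\label{transport}
Let $\rho$ be a test density on $W(z)$, and assume that all the frames involved are $\lambda$-frames. The following hold up to errors $O(\lambda^{-a/4}\|\rho\|_a\|h\|_*)$.
\begin{enumerate}
\item For $n\le2C_1\log\lambda$,
\[
\int\rho(u)\,\cR(h\circ F^n)(u,w)\,du=\int\rho(u)\,\cR h(F^nu,B^nw(u))\,du.
\]
\item If $(z',w')$ is close to $(z,w)$ with displacement $v$, then
\[
\int\rho(\pi u')\,\cR h(u',w')\,du'=\iint\rho(u)\,\Psi\big(s-w^{-1}\alpha v(u)\big)h(\exp_uws)\,ds\,du.
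\]
\end{enumerate}
The same is true with $\Psi$ replaced by a fixed scalar Schwartz function.
\end{lemma}

\begin{proof}
The region $|s|>\Lambda^2$ is negligible, and outside it $|ws|\le\delta$. In (2), the left side is an integral over the surface
\[
\iota(u,s)=\exp_{u'}w'(u')s,\qquad u'=\exp_uv(u).
\]
We compare it with the surface $\Sigma=\{\exp_uy:y\in N^c_u,\ |y|\le C\delta\}$, on which we use the coordinates $(u,s)$ given by $y=w(u)s$. Both surfaces have tangent planes $O(\delta^a)$-close to $E^c\oplus E^u$. Both parametrizations have Jacobian $|\det w|(1+O(\lambda^{-a/2}))$. Moreover $\iota(u,s)=\exp_{u_1}y$, where $\dist(u,u_1)=O(\delta)$ and
\[
y=v(u)+w(u)s+O\big(\delta^2+\lambda^{-a/2}\Lambda^2\|w^{-1}\|^{-1}\big).
\]

Slide $\iota(u,s)$ along its stable leaf to $\Sigma$. This changes $h$ by $O(\delta\|h\|_*)$, and it changes $y$ by a vector of $N^s$, up to $O(\delta^{1+a})$. In coordinates we get a continuous injective map
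\[
(u,s)\mapsto\big(u+O(\delta),\ s+w^{-1}\alpha v(u)+O(\lambda^{-a/3})\big).
\]
By F3 its Jacobian is $1+O(\lambda^{-a/3})$. Being uniformly close to a shear, it covers all but a negligible part of the integral on the right side. Change variables, and use the bound on $\nabla\Psi$ and the H\"older continuity of $\rho$ and $w^{-1}\alpha v$. This proves (2) with error $O(\lambda^{-a/3})$.

For one step of (1), repeat the argument on the leaf of $Fz$ with the frame $Bw$, with $v=0$ and $\iota(Fu,s)=F(\exp_uws)$. By F2 the errors of successive steps add up to $O(n\lambda^{-a/3})$.
\end{proof}

\section{A regularization inequality}\label{s4}

On each unstable leaf let $du^F$ be the measure with density
\[
u\mapsto\prod_{i\ge1}J^u(F^{-i}z)/J^u(F^{-i}u),
\]
where $J^u$ is the unstable Jacobian and $z$ is a point of the leaf. Up to a constant it does not depend on $z$. For $x,y$ in the same leaf let $\vartheta(x,y)=(\frac12-\dist_u(x,y))_+$. Define
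\[
\cM h(x)=\int\frac{\vartheta(x,y)}{\int\vartheta(x',y)\,du^F(x')}\,h(y)\,du^F(y).
\]
Thus $\cM h(x)$ is the integral of $h$ against a test density on $W(x)$. This density has bounded norm and depends on $x$ in a H\"older way; we may assume that the exponent is $a$. The aim of this section is the following inequality.

\begin{proposition}\label{reg}
Assume H2 and H3. If $\cU$ is small, there are $C,\gamma>0$ and $\theta_1<1$ such that for all $F\in\cU$ and $n\ge0$
\[
\|\cM(\varphi\circ F^n)\|_{C^\gamma}\le C\|\varphi\|_\infty+C\theta_1^n\|\varphi\|_{C^1}.
\]
\end{proposition}

It will follow from an estimate at a single frequency.

\begin{proposition}\label{high}
Assume H2 and H3. There is $\beta>0$ such that the following holds for every small $\eta$, if $\cU$ is small. Let $n=\lceil C_1\log\lambda\rceil$ and $\|h\|_*\le1$. Let $\rho$ be a real test density on a plaque $W$ with $\|\rho\|_a\le1$, and let $\lambda w$ be an isometry at the center of $W$. Then
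\[
\Big|\int\rho(u)\,\cR(h\circ F^n)(u,w)\,du\Big|\le\lambda^{-\beta}.
\]
\end{proposition}

We keep this notation until the end of Section \ref{count}, and we always take $\beta<a/15$.

\begin{definition}
A pair $(z,w)$ is \emph{$(R,c)$-coherent} for a function $g$ if there is $G\in\cH$ with $|G|\ge\lambda^{-3\beta}$ such that
\[
\Big|\int\rho(u)\big(\cR g(u,w)-G\big)du\Big|\le c\|\rho\|_a|G|
\]
for all operator valued test densities supported in $W(z,R)$. A time $i\in[0,n)$ is $(R,c)$-coherent for $z\in W$ if $(F^iz,B^iw(z))$ is $(R,c)$-coherent for $h\circ F^{n-i}$.
\end{definition}

Let $Z=Z(\beta_0,R,c)$ be the set of $z\in W$ for which all but at most $3\beta_0n$ times are $(2R,c/2)$-coherent. Proposition \ref{high} follows at once from the next two lemmas.

\begin{lemma}\label{many}
For every $\beta_0>0$ there is $R>0$ with this property. For every $c>0$, if $\beta$ is small and the inequality of Proposition \ref{high} fails, then $Z$ contains a set of leaf volume at least $\lambda^{-3\beta}$.
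\end{lemma}

\begin{lemma}\label{few}
There is $\beta_0>0$ such that for every small $R>0$ there is $c>0$ with this property. If $\eta$ and then $\cU$ are small, $Z$ is contained in a set of leaf volume at most $\lambda^{-1}$.
\end{lemma}

\subsection{A large average produces many coherent orbits}

\begin{proof}[Proof of Lemma \ref{many}]
Put $g(u)=\cR h(F^nu,B^nw(u))$, so that $|g|\le C$. Use Lemma \ref{transport} and write $\rho=(\rho+2)-2$. We find a probability measure $\nu$ on $W$, whose density has bounded log-H\"older norm, with $|\int g\,d\nu|\ge C^{-1}\lambda^{-\beta}$.

We first choose a filtration, using random partitions as in \cite{CKR}. On the leaf containing $F^iW$, order a maximal $\frac14$-separated set and pick $t$ uniformly in $[\frac14,\frac12]$. Assign each point to the first center within distance $t$. This gives a partition $\mathcal Q_i$ into sets of diameter at most $1$. It cuts a given ball of radius $t'$ with probability at most $Ct'$. Make these choices independently for different $i$, and let $\cP_j=\bigvee_{i\le j}F^{-i}\mathcal Q_i$ on $W$.

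Call $j$ \emph{interior} for $z$ if the atom of $\cP_j$ at $z$ contains $F^{-j}W(F^jz,2R)$. Let $Y_i$ be the number of $q\ge0$ for which $\mathcal Q_i$ cuts $W(F^iz,2R\theta^q)$. For fixed $z$ the $Y_i$ are independent, and $\EE\,\theta^{-Y_i/2}\le1+CR$. So for small $R$ the event $\sum_{i<n}Y_i\ge\beta_0n$ has probability at most $\theta^{\beta_0n/4}$. A time $j$ which is not interior lies in some interval $[i,i+Y_i)$, unless $z$ is within $\theta^j$ of $\partial W$. By Fubini's theorem we can fix the partitions so that, outside a set of measure $C\theta^{\beta_0n/4}$, all but $2\beta_0n$ times $j<n$ are interior.

From now on expectations refer to $\nu$. Let $G_j=\EE(g\mid\cP_j)$, and put
\[
D_j=\sum_{i\ge0}\theta^{ai}\,\EE\big(|G_{j+i+1}-G_{j+i}|^2\mid\cP_j\big),\qquad
\mathcal E_j=|G_j|^2+\theta^aD_j\le C.
\]
Orthogonality of martingale differences gives
\begin{equation}\label{sub}
\EE(\mathcal E_{j+1}\mid\cP_j)=\mathcal E_j+(1-\theta^a)D_j.
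\end{equation}
Let $\rho$ be a test density at time $j$. The function $\rho\circ F^j$ oscillates by at most $\theta^{ai}\|\rho\|_a$ on atoms of $\cP_{j+i}$. Expanding $g-G_j$ in martingale differences and using the Cauchy--Schwarz inequality, we get
\begin{equation}\label{weak}
\big|\EE\big(\rho\circ F^j\,(g-G_j)\mid\cP_j\big)\big|\le C\|\rho\|_aD_j^{1/2}.
\end{equation}

Call $j$ \emph{slow} if $D_j\le c_1^2|G_j|^2$. Suppose that $j$ is slow and interior, and that $\mathcal E_j\ge\lambda^{-4\beta}$. If $c_1$ is small in terms of $c$, then \eqref{weak}, bounded distortion and Lemma \ref{transport}(1) show that $j$ is $(2R,c/2)$-coherent, with $G=G_j$.

Let $n_j$ count the times before $j$ which are not slow. By \eqref{sub} there is $c_2>0$, depending only on $c_1$ and $\theta^a$, such that $(1+c_2)^{-n_j}\mathcal E_j$ is a submartingale. Stop it at time $n$, or earlier if $\mathcal E_j<\lambda^{-4\beta}$. This gives
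\[
C^{-1}\lambda^{-2\beta}\le\lambda^{-4\beta}+C(1+c_2)^{-\beta_0n}
+C\nu\big\{\min_{j<n}\mathcal E_j\ge\lambda^{-4\beta},\ n_n\le\beta_0n\big\}.
\]
Since $n\ge C_1\log\lambda$, the lemma follows for small $\beta$.
\end{proof}

\subsection{Two coherent plaques}

The next lemma says that if two coherent plaques have a bounded relative phase, then this phase is almost constant.

\begin{lemma}\label{gap}
For all $R,t_*>0$ there is $c>0$ with this property. Let $(z',w')$ and $(z'',w'')$ be $(R,c)$-coherent for the same $g$, with $\|g\|_*\le1$. Suppose that both are close to $(z,w)$, with displacements $v'$ and $v''$. Put $\psi=w^{-1}\alpha(v''-v')$. If $\|\psi\|_a\le\Lambda^{1/2}$ and $\|\omega\cdot\psi\|_a\le1$, then the oscillation of $\omega\cdot\psi$ on $W(z,R/2)$ is at most $t_*$.
\end{lemma}

\begin{proof}
Let $G',G''$ be the vectors given by coherence. By symmetry we may assume $|G''|\le|G'|$. Fix a bump $\rho\ge0$ of integral $1$, supported in $W(z,3R/4)$ and bounded below on $W(z,R/2)$. By \eqref{U}, $\|U(\psi)\|_a\le C$ and $U(\psi)=e^{i\omega\cdot\psi}+O(\Lambda^{-1/2})$. By \eqref{U} and Lemma \ref{transport}(2),
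\[
\int(\rho\circ\pi)\,\cR g(u',w')\,du'=\int\big(\rho\,U(\psi)\big)\circ\pi\ \cR g(u'',w'')\,du''+O(\lambda^{-a/4}).
\]
Apply coherence on both sides and divide by $|G'|\ge\lambda^{-3\beta}$. We get
\[
\Big|\int\rho\,e^{i\omega\cdot\psi}du\Big|\ge1-C_Rc-o(1).
\]
Since $\|\omega\cdot\psi\|_a\le1$, the conclusion follows if $c$ is small.
\end{proof}

Assumption H2 allows us to recover a regular section from its phase. We write $Q=N/\ker\xi$, and note that $\xi\alpha$ is well defined on $Q$.

\begin{lemma}\label{compact}
Let $r>r_0$ and $R,\Gamma>0$. If $\cU$ is small there is $c_*>0$ such that every section $v$ of $Q$ over $W(z)$ with $\|v\|_r\le\Gamma|v|_k$, for some $k<r$, satisfies
\[
\sup_{W(z,R/2)}|\xi\alpha v|\ge c_*|\xi(z)|\,|v|_k.
\]
\end{lemma}

\begin{proof}
Otherwise take counterexamples with $F\to F_0$, $c_*\to0$ and $|\xi(z)|=|v|_k=1$. A subsequence converges in $C^{r-1}$. The limit has a nonzero $k$-jet in $Q$ and is annihilated by $\xi\alpha$ near $z$. By H2 it takes values in $N^c/\ker\xi$ there, so it vanishes. This is a contradiction.
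\end{proof}

\subsection{Evolution of displacements}

Consider an orbit $z_i=F^iz$ and a second orbit $z_i'$ on the same stable leaves. When they are near each other, let $v_i$ be the displacement of the unstable leaf of $z'_i$ over $W(z_i)$. The graph transform is tangent to $A$:
\[
\|v_{i+1}-Av_i\|_r\le C_r\|v_i\|_{r+1}^2.
\]
The integer $r$ will be fixed below, before $\eta$. Displacements are bounded in $C^{r'}$ for an $r'$ as large as we like. So interpolation gives, for displacements and their differences,
\begin{equation}\label{interp}
\|v\|_{r+1}\le\Lambda^{1/100}\big(\|v\|_0+\lambda^{-4}\big).
\end{equation}
Put $x_i=\|v_i\|_0+\lambda^{-4}$. If $x_i\le\lambda^{-a/4}$, then induction on $\ell\le C_1\log\lambda$, using \eqref{A1} and \eqref{interp}, gives
\begin{equation}\label{lin}
x_{i+\ell}\le\Lambda x_i,\qquad\|v_{i+\ell}-A^\ell v_i\|_r\le\Lambda^3x_i^2.
\end{equation}

On leaves of dimension greater than one, a displacement can be much larger on a plaque than on a subplaque. The next two lemmas control this effect.

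\begin{lemma}\label{jump}
There is $\eta_1>0$, depending only on $a,\theta,\Theta$, with this property. Let $m=\eta_1\log\lambda+O(1)$. Suppose that the stable distance of $z_j,z_j'$ is at most $\Lambda/\lambda$, and that $|v_j|\le\Lambda/\lambda$ on $W(z_j,\frac12)$. Then $x_i\le\lambda^{-1+a/12}$ for $j-2m\le i\le j$.
\end{lemma}

\begin{proof}
Put $b=a\chi/(160\log\Theta)$, $P=\lceil1/b\rceil$ and $\eta_1=2^{-P-1}a/(80\log\Theta)$. We take $r>2^P$. Let $T=2^{P+1}m$. Up to constant factors, $\Theta^{4T}=\lambda^{a/20}$ and $\theta^T=\lambda^{-2b}$. For $j-2T\le i\le j$ the two orbits are within $\lambda^{-1/2}$ of each other, so $x_i\le\lambda^{-a/4}$ by F1.

Put $\ell_p=2^{p+1}m$ and $y_p=x_{j-\ell_p}$. For $0\le p\le P$ let $k=2^{P-p}$, so that $k\ell_p=T$. By interpolation, $|v_j|_k\le\Lambda^2/\lambda$. By \eqref{lin} and \eqref{A2},
\[
|v_{j-\ell_{p+1}}|_k\le\Lambda^C\Theta^{4T}\big(\lambda^{-1}+y_{p+1}^2\big).
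\]
Now go forward $\ell_p$ steps, using \eqref{A1}, \eqref{interp} and \eqref{lin}:
\[
y_p\le\Lambda^C\Big(\Theta^{4T}(\lambda^{-1}+y_{p+1}^2)+\theta^Ty_{p+1}\Big)
\le\Lambda^{C+1}\lambda^{-1+a/20}+\lambda^{-b}y_{p+1}.
\]
Iterating gives $y_0\le3\Lambda^{C+1}\lambda^{-1+a/20}$. We conclude by \eqref{lin}.
\end{proof}

Trivialize $Q$ over a plaque with uniform bounds. Let $V$ be the space of polynomial sections of degree at most $K$, and let $N_0=\dim V$.

\begin{lemma}\label{regular}
For all $K\ge1$ and $\eta_0>0$, and every large $r$, there is $L_0$ with this property. Let $L\ge L_0$ and $\varepsilon L\le1$, and let $m$ be a large multiple of $L$. Along every orbit there is $k\in[K,r)$ such that all but at most $\eta_0m/(kL)$ of the integers $i\in[0,2m/L)$ satisfy
\begin{equation}\label{regeq}
\|A^{iL}v\|_r\le\theta^{-kL}|A^{iL}v|_k\qquad\text{for all }v\in V.
\end{equation}
\end{lemma}

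\begin{proof}
Let $\mathcal V_i$ be the volume of the unit ball of the norm $v\mapsto\|A^{iL}v\|_r$ on $V$. Let $k_i$ be the largest $k\in[1,r)$ for which \eqref{regeq} fails at $i$, or $0$ if there is none. By \eqref{A1}, in passing from $i$ to $i+1$ the norm of every vector is multiplied by at most $C_r$. The norm of some vector is multiplied by at most $C_r\theta^{k_iL}$. By convexity,
\[
\log\mathcal V_{i+1}-\log\mathcal V_i\ge k_iL\chi-C(r,N_0).
\]
On the other hand, the $K$-jet is a norm on $V$. So \eqref{A2} gives
\[
\log\mathcal V_{2m/L}-\log\mathcal V_0\le2mN_0(K+1)\log\Theta+O(1).
\]
If $L\ge C(r,N_0)$, it follows that $\sum_ik_i\le C_Km/L$, where $C_K$ does not depend on $r$ or $L$. In other words,
\[
\sum_{k\ge1}\#\{i:k_i\ge k\}\le C_Km/L.
\]
Take $r$ so large that $\eta_0\sum_{k=K}^{r-1}1/k>C_K$. Then $\#\{i:k_i\ge k\}\le\eta_0m/(kL)$ for some $k\in[K,r)$.
\end{proof}

The factor $1/k$ is essential: it will pay for the constant $\Theta^{kL}$ in \eqref{A2}. The next lemma is the only place where H3 is used.

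\begin{lemma}\label{size}
Let $w$ be a $\lambda$-frame at $z$ and $\xi=\omega\circ w^{-1}$. Let $z',z''$ lie on the local stable leaf of $z$, with displacements $v',v''$ of $C^1$ norm at most $\delta$. Then $\xi\alpha(v''-v')(z)=O(\lambda^{-1/2})$. If moreover the image of $v''-v'$ in $Q$ is bounded by $1/|\xi(z)|$, then $\|v''-v'\|_1\le\Lambda^{1/4}/\lambda$.
\end{lemma}

\begin{proof}
Up to $O(\delta^2)$, the vector $v'(z)$ is the image in $N^s$ of the stable coordinate of $z'$, and likewise for $z''$. This proves the first claim. For $d=1$ we have $Q=N$, and the second claim follows from \eqref{interp}.

For $d>1$, the same observation gives $\dist(z',z'')\le C\Lambda^{1/10}/\lambda$. By \cite[Theorem A]{PSW}, unstable holonomies are uniformly $\vartheta_0$-H\"older if some iterate satisfies, at every point $x$,
\[
\|DF^{-q}|E^u_{F^qx}\|\,\|DF^q|E^c_x\|\,\|DF^{-q}|E^s_{F^qx}\|^{\vartheta_0}<1.
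\]
By H3 this holds for $F_0$ with $\vartheta_0=1-\eta/100$ and $q$ large. Hence it holds on a small $\cU$. So $\|v''-v'\|_0\le C\Lambda^{11/100}/\lambda$, and we conclude by \eqref{interp}.
\end{proof}

\subsection{Coherent orbits have small entropy}\label{count}

\begin{proof}[Proof of Lemma \ref{few}]
\emph{Constants.} Put $C_0=4a^{-1}\dim M+3d^2+1$ and $C_1=2(C_0+2)/\chi$. Take $\eta_1$ from Lemma \ref{jump} and $K=\lceil1/(\chi\eta_1)\rceil$. Take $\eta_0<1/4$ with $5N_0\eta_0\log\Theta\le\chi/20$. Choose $r>\max(r_0,2^P)$ and then a large $L$ as in Lemma \ref{regular}. Put $C_2=5rLN_0\log\Theta$. Choose $\beta_0$ so that $3\beta_0C_2\le\chi/10$, and so that $[0,n)$ has at most $e^{\chi n/10}$ subsets with at most $3\beta_0n$ elements. Let $m=\eta_1\log\lambda+O(1)$ be a multiple of $L$.

Given $R$, take $c_*$ from Lemma \ref{compact} with $\Gamma=\theta^{-rL}$. Fix $t_0>0$ so that $t_1=(\Theta^4/\theta)^{rL}t_0$ is a small constant. Take $c$ from Lemma \ref{gap} with $t_*=c_*t_0/2$.

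\emph{Reduction to one stable leaf.} Divide $Z$ into at most $\lambda^{C_0}e^{\chi n/10}$ parts. In each part the set $I$ of times which are not coherent is the same. Also, the points $F^nz$ lie within $\lambda^{-4/a}$ of a point $p$, and the frames $B^nw(z)$ are at relative distance at most $\lambda^{-1}$ from each other. Fix one part.

Push forward a small disk through $z$ tangent to $E^c\oplus E^u$. Its images stay in a thin cone around this bundle, where backward iterates expand by at most $\Lambda$. So there is $\tilde z$ with $F^n\tilde z\in W^s_{loc}(p)$ and
\[
\dist(F^i\tilde z,F^iz)\le\lambda^{1-4/a}\qquad(0\le i\le n).
\]
Give $\tilde z$ the frame whose $n$-th iterate is nearest to $B^nw(z)$. At all these times the displacement between the two orbits has $C^1$ norm at most $\lambda^{-2}$. By Lemma \ref{transport}(2), every time outside $I$ is $(R,c)$-coherent for the orbit of $\tilde z$ with this frame. Let $Y$ be the set of the points $\tilde z$. To simplify notation we drop the tildes.

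\emph{Classes.} A subset $X\subset Y$ is a \emph{$j$-class} if it has a point $z$ such that, for all $z'\in X$, the stable distance from $z_j$ to $z'_j$ is at most $\Lambda/\lambda$ and the displacement $v_j(z')$ is at most $\Lambda/\lambda$ on $W(z_j,\frac12)$. By F1, $Y$ is an $n$-class. We claim the following.

\smallskip
\noindent$(*)$ \emph{If $j>m$, then for every $j$-class $X$ there is $j'\in[j-m,j-m/2]$ such that $X$ is covered by at most}
\[
\Lambda^C\exp\big(\chi m/20+C_2\,\#(I\cap[j',j))\big)
\]
\emph{$j'$-classes, where $C$ does not depend on $\eta$.}
\smallskip

To prove it, let $w_i$ be the frames along the orbit of $z$, and put $\xi_i=\omega\circ w_i^{-1}$. By Lemma \ref{jump} and \eqref{interp}, all displacements $v_i(z')$ with $j-2m\le i\le j$ are much smaller than $\delta$ in $C^{r+1}$. The orbits in $X$ stay within $\delta$ of each other from time $j-2m$ to time $n$. Their frames agree at time $n$ up to $2\lambda^{-1}$. Each backward step adds a relative error $O(\delta^a)$, which is later amplified by at most $\Lambda$. Hence, at the times $j-2m\le i\le j$, all these orbits are close to that of $z$ in the sense of Section \ref{s3}.

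Let $\mathsf p(z')\in V$ be the Taylor polynomial of degree $K$ of the image of $v_{j-2m}(z')$ in $Q$. By \eqref{lin}, \eqref{A1} and the choice of $K$, in $Q$ we have
\begin{equation}\label{poly}
\|v_i(z')-A^{i-j+2m}\mathsf p(z')\|_r\le\lambda^{-4/3}\qquad(j-m\le i\le j).
\end{equation}
Apply Lemma \ref{regular} from time $j-2m$, obtaining $k$. We only use times $i\equiv j$ modulo $L$. We call such a time \emph{regular} if it corresponds to an index satisfying \eqref{regeq}. There is a regular time $j'\in[j-m,j-m/2]$. Define norms on $V$ by
\[
q_i(\mathsf p)=|\xi_i(z_i)|\ |A^{i-j+2m}\mathsf p|_k.
\]
By \eqref{A2}, and since $L$ is large, $q_i\le\Theta^{4kL}q_{i+L}$. By the definition of a class and \eqref{poly}, $\mathsf p(X)$ has $q_j$-diameter at most $\Lambda^3$. So it is covered by $\Lambda^C$ sets of $q_j$-diameter at most $t_0$.

We now go backwards from $j$ to $j'$ in steps of $L$. Let $X'\subset X$ be such that $\mathsf p(X')$ has $q_{i+L}$-diameter at most $t_0$. Its $q_i$-diameter is at most $\Theta^{4kL}t_0$. So it is always covered by $\Theta^{5kLN_0}$ sets of $q_i$-diameter at most $t_0$.

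If $i$ is regular and $i\notin I$, no subdivision is needed. Indeed, let $z',z''\in X'$ and $v=v_i(z'')-v_i(z')$. By \eqref{regeq} and \eqref{poly}, the image of $v$ in $Q$ has $C^r$ norm at most $2t_1/|\xi_i(z_i)|$. Since $t_1$ is small, $\|\xi_i\alpha v\|_a\le1$. By Lemma \ref{size}, $\|w_i^{-1}\alpha v\|_a\le\Lambda^{1/2}$. Thus Lemma \ref{gap} applies. Together with the first claim of Lemma \ref{size}, it gives
\[
|\xi_i\alpha v|\le t_*+o(1)\qquad\text{on }W(z_i,R/2).
\]
By \eqref{poly} and Lemma \ref{compact}, $q_i(\mathsf p(z'')-\mathsf p(z'))\le t_0$, as asserted.

The times which are not regular therefore cost a total factor of at most $\Theta^{5N_0\eta_0m}\le e^{\chi m/20}$. Each time in $I$ costs at most $e^{C_2}$. Finally $j'$ is regular, so \eqref{regeq}, \eqref{poly} and Lemma \ref{size} show that each of the sets obtained is a $j'$-class, with any of its points as center. This proves $(*)$.

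\emph{Conclusion.} Apply $(*)$ repeatedly, starting from $Y$. Each step lowers $j$ by at least $m/2$, so the number of steps is bounded independently of $\lambda$ and $\eta$. For small $\eta$ we cover $Y$ by at most $\lambda e^{\chi n/5}$ classes, each with $j\le m$. Two orbits in such a class stay within $\lambda^{-1/3}$ of each other at all times in $[0,n]$. The corresponding points of $Z$ lie in the same plaque $W$, so they are within $C\theta^n$ of each other. Hence $Z$ is covered by balls of total leaf volume at most
\[
C\lambda^{C_0+1}e^{3\chi n/10}e^{-\chi n}\le\lambda^{-1}.
\]
\end{proof}

\subsection{Proof of the inequality}

\begin{proof}[Proof of Proposition \ref{reg}]
Fix $\eta\le\beta/(d+1)$ for which Proposition \ref{high} holds. Let $\kappa$ be a Schwartz function of integral $1$, whose Fourier transform is constant on $|\omega|\le\frac12$ and supported in $|\omega|\le1$. Let $\rho$ be a real test density with $\|\rho\|_a\le1$, and let $w$ be an isometry at the center of its plaque. Put
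\[
J(\lambda)=\iint\rho(u)\kappa(s)\,\varphi\circ F^n(\exp_u\lambda^{-1}ws)\,ds\,du,
\qquad E=\|\varphi\|_\infty+\theta_1^n\|\varphi\|_{C^1},
\]
where $\theta_1=\max(\theta^{1/2},e^{-a/(16C_1)})$. We claim that for all $\lambda\ge1$
\begin{equation}\label{thick}
\Big|J(\lambda)-\int\rho\,\varphi\circ F^n\,du\Big|\le C\lambda^{-\eta}E.
\end{equation}
This is trivial for bounded $\lambda$. If $\lambda\ge e^{n/(2C_1)}$, then Lemma \ref{transport}(1) and the Lipschitz continuity of $\varphi$ bound the left side by $C\lambda^{-a/4}\|\varphi\|_{C^1}\le C\lambda^{-a/8}E$.

If $\lambda<e^{n/(2C_1)}$, consider $J(\lambda)-J(2\lambda)$. It is given by the kernel $\kappa_0(s)=\kappa(s)-2^d\kappa(2s)$, whose Fourier transform is supported in $\frac12\le|\omega|\le2$. Replacing $\kappa_0(s)$ by $\kappa_0(s)\zeta(s/\Lambda)$ costs $O(\Lambda^{-1}\|\varphi\|_\infty)$. The new kernel is a superposition of the zeroth components of the kernels $\Psi$, over $\omega$, with total weight $O(\Lambda^d)$. Apply Proposition \ref{high} to $h=\varphi\circ F^{n-\lceil C_1\log\lambda\rceil}$, for which $\|h\|_*\le CE$. We get
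\[
|J(\lambda)-J(2\lambda)|\le C(\Lambda^{-1}+\Lambda^d\lambda^{-\beta})E\le C\lambda^{-\eta}E.
\]
Summing over dyadic multiples of $\lambda$ proves \eqref{thick}.

Now let $x,x'$ be nearby points, and define $\lambda$ by $\dist(x,x')^a=\lambda^{-2}$. By \eqref{thick}, we can replace $\cM(\varphi\circ F^n)$ at $x$ and at $x'$ by the corresponding integrals $J(\lambda)$, taken with nearby frames. The displacement between the two plaques is $O(\lambda^{-2})$. By Lemma \ref{transport}(2) the two integrals differ by $O(\lambda^{-a/4}E)$. The inequality follows with $\gamma=a\eta/2$.
\end{proof}

\section{A general statement on convergence and stability}\label{s5}

\begin{theorem}\label{general}
Let $F_0$ be a $C^\infty$ partially hyperbolic diffeomorphism with isometric center satisfying H1, H2 and H3. Then \eqref{E} holds on a neighborhood of $F_0$, and $F_0$ has stable statistics.
\end{theorem}

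\begin{proof}
The adjoint of $\cM$ on $L^2(du^F)$ is a local average which fixes constants. The density of $F^\ell_*(\rho\,du)$ with respect to $du^F$ is a constant times an $a$-H\"older function composed with $F^{-\ell}$. Hence
\begin{equation}\label{M}
\Big|\int\rho\,(h-\cM h)\circ F^\ell\,du\Big|\le C\theta^{a\ell}\|\rho\|_a\|h\|_\infty.
\end{equation}

\emph{The unperturbed map.} Take $F=F_0$ and $\varphi\in C^1$. By Proposition \ref{reg}, the functions $\varphi_n=\cM(\varphi\circ F_0^n)/\cM1$ are uniformly $\gamma$-H\"older. By \eqref{M},
\[
\varphi_{n+\ell}(x)=\int\varphi_n\,d\nu_{x,\ell}+O(\theta^{a\ell}).
\]
Here $\nu_{x,\ell}$ is $\cM1$ times the image under $F_0^\ell$ of a probability test density. Its mass is $1+O(\theta^{a\ell})$. By H1 and bounded distortion, for each $t>0$ there is $c(t)>0$ such that $\nu_{x,\ell}$ gives mass at least $c(t)$ to every ball of radius $t$, for all $x$ and all large $\ell$. Let $m_+=\limsup\max\varphi_n$ and $m_-=\liminf\min\varphi_n$. Let $\ell\to\infty$, and then let $n\to\infty$ along a sequence realizing $m_-$. We get
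\[
m_+\le(1-c(t))\,m_++c(t)\,(m_-+Ct^\gamma).
\]
So $m_+=m_-$, and $\varphi_n$ converges uniformly to a constant. By compactness, the convergence is uniform over bounded subsets of $C^1$.

\emph{The perturbed maps.} Put $b=\gamma/2$ and
\[
e_n=\sup_{\|\varphi\|_{C^b}\le1}\ \inf_{y\in\mathbb R}\ \sup_{\|\rho\|_a\le1}\Big|\int\rho\,(\varphi\circ F^n-y)\,du\Big|,
\]
with $e_n=e_0$ for $n<0$. Given $\|\varphi\|_{C^b}\le1$ and an integer $i_0$, mollification gives $\varphi=\phi+\sum_{i>i_0}\phi_i$, with
\[
\|\phi\|_\infty\le C,\quad\|\phi\|_{C^1}\le C2^{i_0},\quad
\|\phi_i\|_\infty\le C2^{-bi},\quad\|\phi_i\|_{C^1}\le C2^{(1-b)i}.
\]
Choose an integer $C_3$ with $\theta_1^{C_3}\le\frac12$. Proposition \ref{reg} gives $\|\cM(\phi_i\circ F^{C_3i})\|_{C^b}\le C2^{-bi}$. Fix $i_0$ so that $C\sum_{i>i_0}2^{-bi/2}\le\frac14$.

By the first part of the proof there is a large $n_0$ such that $\cM(\phi\circ F_0^{n_0}-y)$ is uniformly as small as we like, for a suitable bounded constant $y$. By continuity the same holds for all $F$ in a smaller neighborhood. By Proposition \ref{reg} this function is bounded in $C^\gamma$, independently of $n_0$. By interpolation we can therefore arrange that its $C^b$ norm is at most $\frac14$. Now \eqref{M} gives
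\[
e_n\le\tfrac14e_{n-n_0}+C\theta^{a(n-n_0)}+C\sum_{i>i_0}2^{-bi}\big(e_{n-C_3i}+\theta^{a(n-C_3i)_+}\big).
\]
Choose $\sigma\in(0,a\chi)$ with $e^{\sigma n_0}\le2$ and $e^{\sigma C_3}\le2^{b/2}$. Induction gives $e_n\le Ce^{-\sigma n}$, uniformly in $F$.

By F2, the optimal constants $y$ at times $n$ and $n+\ell$ differ by $O(e^{-\sigma n})$. Their limit is a positive normalized linear functional of $\varphi$. This is the measure $\mu_F$, and \eqref{E} holds. We conclude by Theorem \ref{response}.
\end{proof}

\begin{remark}\label{supp}
Suppose that $F_0$ preserves a smooth volume. An observation from \cite{TZ2} then shows that $\mu_F$ has full support. Indeed, for $F$ near $F_0$ we have $F^n_*\vol\ge e^{-\sigma n/2}\vol$. Comparing with S1 for large $n$ gives $\int\varphi\,d\mu_F>0$ for every smooth nonzero $\varphi\ge0$. Hence $F$ is topologically mixing. We make no claim about the support when $F_0$ is dissipative.
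\end{remark}

\section{Application to toral extensions and Anosov flows}\label{s6}

We now prove Theorem \ref{thB}. In all three families the center is isometric. Moreover $F_0$ commutes with a smooth action of $\mathbb R$ or $\mathbb T^d$ along $E^c$, which preserves the splitting. Assumption H3 is clear in cases (1) and (2). In case (3),
\[
\|Df^{-n}|E^s\|\le C|\det(Df^{-n}|E^s)|\le C'\|Df^{-n}|E^u\|^{-1},
\]
so H3 holds as well. Having a neighborhood on which \eqref{E} holds is an open condition. By Theorem \ref{response} it implies stable statistics at every map of the family satisfying it. So by Theorem \ref{general} it remains to prove the following.

\begin{proposition}
In each family, every map can be $C^\infty$ approximated by maps satisfying H1 and H2. For flows, time changes are enough.
\end{proposition}

\begin{proof}
Fix two distinct closed orbits $\Gamma,\Gamma'$ of the flow. For extensions, let $\Gamma,\Gamma'$ be the preimages of two distinct periodic orbits of $f$.

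\emph{Density of unstable leaves.} For a flow, make a small time change so that the periods of $\Gamma$ and $\Gamma'$ are rationally independent. A transitive Anosov flow either has all strong unstable leaves dense or is a suspension with constant roof \cite{P}. So H1 holds.

For an extension, let $q,q'$ be the two periods, and let $s,s'$ be the sums of $\tau$ over the two orbits. Perturb $\tau$ so that $q's-qs'$ generates a dense subgroup of $\mathbb T^d$. Let $Y$ be a minimal set of the unstable foliation, and let $H<\mathbb T^d$ be its stabilizer. The unstable foliation of $f$ is minimal, so $Y$ projects onto $M_0$. Two minimal sets which meet are equal. Hence the fibers of $Y$ are cosets of $H$, and $F_0(Y)=Y+y_0$ for some $y_0$. It follows that $s-qy_0$ and $s'-q'y_0$ lie in $H$. So $q's-qs'\in H$, which gives $H=\mathbb T^d$ and H1.

The remaining perturbations vanish near $\Gamma\cup\Gamma'$, so they preserve H1.

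\emph{Reduction of H2 to a finite dimensional condition.} To treat all covectors $\xi$ at once, consider the bundle
\[
\hat Q=\mathrm{Hom}(N^c,N)/\mathfrak{sl}(N^c),\qquad T(v)=\operatorname{tr}(\alpha v).
\]
For $d=1$ this is just $N$, with $T=\alpha$. We have $T(\xi\otimes v)=\xi(\alpha v)$. Let $\bar v$ denote the image of $v\in\hat Q$ in $\mathrm{Hom}(N^c,N/N^c)$. If $\bar v=0$ and $T(v)=0$, then $v=0$.

Fix $p\in\Gamma$. Composing an iterate of $F_0$ with the central action, we get a partially hyperbolic map $\Phi$ which fixes $p$ and has the same splitting. Lemma \ref{graph} applies to $\Phi$ and $\hat Q$, with $\varepsilon=0$. In the rest of the proof $A,\theta,\Theta$ refer to $\Phi$. Choose $K$ with $2\Theta\theta^K<\frac12$, and put $r_0=K+2$. These choices are valid for nearby systems too.

Let $\mathcal S$ be the space of sections $u_0$ of $\hat Q$ over $W(p)$ which have a backward orbit $Au_{-\ell-1}=u_{-\ell}$ with $\|u_{-\ell}\|_{K+1}=O((2\Theta)^\ell)$. If the $K$-jet of $u_0$ at $p$ vanishes, so do those of all $u_{-\ell}$. Then \eqref{A1} gives $u_0=0$. So $\mathcal S$ has finite dimension, say $D$. We claim that if H2 fails, then some $u_0\in\mathcal S$ has $\bar u_0\not\equiv0$ and $T(u_0)\equiv0$.

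Let $\xi,v$ violate H2, so that $v\notin N^c$ on an open subset of a leaf. The stable manifold of $\Gamma$ meets this set. After moving by $F_0$ and the central action, we may assume that it contains a point $z$ with $\Phi^nz\to p$. For large $n$, the section $v_n=A^n(\xi\otimes v)$ is defined over $W(\Phi^nz)$, and $\|v_n\|_{r_0}\ge C^{-1}\Theta^{-n}$. So the sequence $(2\Theta)^n\|v_n\|_{r_0}$ reaches a new maximum infinitely often. At such times
\[
\|v_{n-\ell}\|_{r_0}\le(2\Theta)^\ell\|v_n\|_{r_0}
\]
for every $\ell$ for which the left side is defined. Using \eqref{A1} with a fixed large $\ell$, and then \eqref{A2}, we get $\|v_n\|_{r_0}\le C|v_n|_K$. Divide by $\|v_n\|_{r_0}$ and pass to a limit in $C^{K+1}$, for all $\ell$ simultaneously. We obtain a nonzero $u_0\in\mathcal S$ with $T(u_0)\equiv0$, and therefore $\bar u_0\not\equiv0$. This proves the claim.

\emph{The perturbation.} Let $U_0$ be a compact piece of the unstable manifold of $\Gamma$ containing the backward orbit of $W(p,2)$ under the flow or under $F_0$. A perturbation supported away from $U_0$ does not change $W(p)$, the bundle $\hat Q$ over it, or $\mathcal S$.

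The points of $W(p)$ whose forward orbits converge to $\Gamma'$ are dense, even after finitely many orbits are removed. So we can choose finitely many such points $x_1,\dots,x_J$, on distinct orbits of the flow or of $f$, with this property: every $u\in\mathcal S$ with $\bar u\not\equiv0$ has $\bar u(x_j)\ne0$ for at least $D$ indices $j$. On the forward orbit of each $x_j$ choose a small ball, disjoint from $U_0\cup\Gamma'$. Take it so small that the forward orbit of $x_j$ crosses it only once and the other forward orbits avoid it. For extensions the balls are taken in $M_0$.

Let $g$ be a smooth function supported in these balls. For an extension, replace $\tau$ by $\tau+g$. A stable vector over $e\in E^s_f$ then changes by the central vector $-\sum_{i\ge0}Dg(Df^ie)$. For a flow $\phi^t$, divide the generator by $1+g$. A stable vector $e$ at $x_j$ then changes by a central vector of signed size $\pm\int_0^\infty Dg(D\phi^te)\,dt$.

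In both cases a finite dimensional family of functions $g$ changes $\alpha(x_j)$ by arbitrary small linear maps $N/N^c\to N^c$, independently for each $j$. Thus $T(u(x_j))$ changes by an arbitrary small linear functional of $\bar u(x_j)$. For a given $u$ with $\bar u\not\equiv0$, the conditions $T(u(x_j))=0$ define an affine set of parameters of codimension at least $D$. The unit sphere of $\mathcal S$ has dimension $D-1$. So the union of these sets is a semialgebraic set of positive codimension. For every small parameter outside it, the claim shows that H2 holds.
\end{proof}

\end{document}
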